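\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Minimal varieties with rough asymptotic boundary]{Mass bounds and regularity at infinity for minimal varieties in hyperbolic space with rough asymptotic boundary}
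\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study stationary integral $n$-varifolds in hyperbolic space, in any codimension, assuming only that the conical limit set has finite $(n-1)$-dimensional measure. We prove that at almost every point of this set the varifold has a unique tangent half-plane with finite integer multiplicity, and that its asymptotic volume ratio equals the integral of this multiplicity against visual measure. No bound on the mass and no smoothness or flatness of the boundary is assumed. As a consequence, every area-minimizing current asymptotic to a Lipschitz submanifold or to a rectifiable Jordan curve is an integral current up to infinity and obeys a sharp a priori mass bound. This settles, for rough boundaries and all multiplicities, the finite mass question underlying F.-H.~Lin's problem of regularity at infinity.
\end{abstract}

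\maketitle
\tableofcontents

\section{Introduction}

We realize hyperbolic space as
\[
\Hy^m=\{X=(x,t)\in\R^{m-1}\times\R_+\},\qquad g=t^{-2}|dX|^2,
\]
and identify $\R^{m-1}$ with $\{t=0\}$. We fix $2\leq n<m$ and write $d=n-1$. Anderson \cite{And} showed that every closed oriented smooth $d$-dimensional submanifold $\Gamma\subset\R^{m-1}$ is the asymptotic boundary of a complete area-minimizing $n$-current. Wood \cite{Wood} recently extended this to integral cycles and to conformally compact asymptotically locally hyperbolic manifolds.

The behavior of such currents near $\Gamma$ was first described by Hardt and Lin \cite{HL}, for hypersurfaces with $C^{1,\alpha}$ boundary. Higher regularity and boundary expansions are due to Lin \cite{LinInv} and to Han and Jiang \cite{HJ}.

In higher codimension a new difficulty appears, since minimality alone gives no local bound for the mass of an integral current. Lin \cite{Lin} proved regularity at infinity for flat chains modulo $2$, and left open both the mass bound and the regularity for integral currents. For $C^{1,\alpha}$ boundaries of multiplicity one, Jiang and Xie \cite{JX1} proved regularity when the current is normal in the Euclidean metric, or when its local mass grows at most at a certain doubly exponential rate. In \cite{JX2} they removed the growth condition, using the theorem of Colding and Minicozzi \cite{CM1} that a stationary varifold confined to a thin slab satisfies a doubling estimate.

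These arguments need $\Gamma$ to be nearly flat at every point and every small scale. They do not apply to a general Lipschitz submanifold, or even to a polygon. In fact, in a wide Euclidean cone a stationary varifold can have arbitrary volume growth \cite{CM2}.

\medskip
Our first goal is to obtain the mass bound without flatness. Let $\cB_R(p)$ be the hyperbolic ball with center $p=(x_p,t_p)$, and let $v(R)$ be the volume of a ball of radius $R$ in $\Hy^n$. The visual metric seen from $p$ has length element $\lambda_p(\xi)|d\xi|$, where
\[
\lambda_p(\xi)=\frac{2t_p}{|p-\xi|^2},\qquad \xi\in\R^{m-1}.
\]
An \emph{area-minimizing current} is a locally integral $n$-current $T$ in $\Hy^m$, without boundary, which minimizes hyperbolic mass under compactly supported perturbations. Its hyperbolic mass measure is $\|T\|$. Its \emph{asymptotic boundary} is the set of limit points of $\supp T$ in $\R^{m-1}\cup\{\infty\}$.

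\begin{theorem}[From Lipschitz boundaries to integral currents]\label{thm-Lip}
Let $\Gamma\subset\R^{m-1}$ be a closed $d$-dimensional Lipschitz submanifold, or a rectifiable Jordan curve if $n=2$. Let $T$ be any area-minimizing current whose asymptotic boundary is contained in $\Gamma$. Then $T$ is an integral current in Euclidean $\R^m$, and $\partial T=\sum_iQ_i\cur{\Gamma_i}$, where $\Gamma_i$ are the orientable components of $\Gamma$ and $Q_i\in\mathbb Z$. For all $p\in\Hy^m$ and $R>0$,
\begin{equation}\label{eq-sharp}
\frac{\|T\|(\cB_R(p))}{v(R)}\leq\frac1{|\mathbb S^d|}\int\lambda_p^d\,d\|\partial T\|,
\end{equation}
and equality holds in the limit $R\to\infty$.
\end{theorem}

Here $\|\partial T\|$ is the Euclidean mass measure. The integers $Q_i$ are topological degrees, so \eqref{eq-sharp} is an a priori estimate. For a Lipschitz submanifold it gives
\[
\|T\|(\cB_1(p))\leq C(\Gamma)\max_i|Q_i|\qquad\text{for all }p\in\Hy^m,
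\]
whatever the Lipschitz constant. Theorem \ref{thm-Lip} is a special case of a criterion valid for all compact sets of finite measure.

\begin{definition}\label{def-span}
Let $\Gamma\subset\R^{m-1}$ be a compact set containing the asymptotic boundary of $T$. Let $Z_s$ be the vertical projection to $\R^{m-1}$ of the slice $\partial(T\res\{t>s\})$. We say that $T$ \emph{spans} an integral $d$-cycle $B$ supported in $\Gamma$ if, for each neighborhood $U$ of $\Gamma$ in $\R^{m-1}$, the cycle $Z_s$ is homologous to $B$ in $U$ for almost every small $s$.
\end{definition}

\begin{theorem}[Normality Theorem]\label{thm-normal}
Let $\Gamma\subset\R^{m-1}$ be compact with $\cH^d(\Gamma)<\infty$, and let $T$ be an area-minimizing current whose asymptotic boundary is contained in $\Gamma$. The following are equivalent:
\begin{enumerate}
\item $T$ spans some integral cycle $B$ supported in $\Gamma$;
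\item $\|T\|(\cB_R(p))=O(e^{dR})$ as $R\to\infty$;
\item $T$ is a normal current in $\R^m$.
\end{enumerate}
In this case $T$ is an integral current, $\partial T=B$, and \eqref{eq-sharp} holds, with equality in the limit $R\to\infty$. In particular, if $T$ spans the zero cycle, then $T=0$.
\end{theorem}

\medskip
Our second goal is a theory of regularity at infinity which requires neither minimization nor any structure of the boundary. The two theorems above are deduced from it.

\begin{assumption}\label{ass}
$V$ is a stationary integral $n$-varifold in $\Hy^m$, and its support $\Sigma$ is bounded in $\R^m$.
\end{assumption}

Boundedness can be arranged by an isometry unless the asymptotic boundary is the whole sphere. For $a>0$, let $\Gamma_a$ be the set of $\xi\in\R^{m-1}$ for which there are $(x_j,t_j)\in\Sigma$ with $t_j\to0$ and $|x_j-\xi|<at_j$. The \emph{conical limit set} is $\Gamma_c=\bigcup_a\Gamma_a$. It is a Borel subset of the asymptotic boundary. We write $V_{\xi,r}$ for the image of $V$ under the hyperbolic isometry $X\mapsto(X-\xi)/r$.

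\begin{theorem}[From finite measure to tangent half-planes]\label{thm-tan}
Suppose that Assumption \ref{ass} holds and $\cH^d(\Gamma_c)<\infty$. Then $\Gamma_c$ is countably $d$-rectifiable, and for $\cH^d$-almost every $\xi\in\Gamma_c$ there is an integer $1\leq\theta(\xi)<\infty$ such that
\[
V_{\xi,r}\longrightarrow\theta(\xi)\,|H_\xi|\quad\text{as }r\to0,\qquad H_\xi=T_\xi\Gamma_c\times\R_+,
\]
as varifolds in $\Hy^m$. If $\theta(\xi)=1$, then in every cone $\{|x-\xi|<at\}$ the set $\Sigma$ is a smooth submanifold near $\xi$, and its tangent planes converge to that of $H_\xi$.
\end{theorem}

The function $\theta$ accounts for all of the mass at infinity.

\begin{theorem}[Volume Growth Theorem]\label{thm-vol}
Suppose that Assumption \ref{ass} holds. If $\cH^d(\Gamma_c)<\infty$, then for every $p\in\Hy^m$,
\begin{equation}\label{eq-vol}
\lim_{R\to\infty}\frac{\|V\|(\cB_R(p))}{v(R)}=\frac1{|\mathbb S^d|}\int_{\Gamma_c}\theta\,\lambda_p^d\,d\cH^d\in[0,\infty].
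\end{equation}
If $\cH^d(\Gamma_c)=\infty$, the limit is infinite.
\end{theorem}

Thus $V$ has the volume growth of $\Hy^n$ exactly when it has a rectifiable boundary at infinity, with integer multiplicity and finite mass.

\begin{remark}\label{rem-sharp}
The hypotheses cannot be dropped.

(a) Finiteness of $\cH^d(\Gamma_c)$ cannot be relaxed to $\sigma$-finiteness. In $\Hy^3$, take the hemispheres over the circles inscribed in all the squares used to build the four-corner Cantor set. Their sum is stationary. Its conical limit set consists of these circles and the Cantor set, which is purely unrectifiable and has positive length.

(b) The conditions of Theorem \ref{thm-normal} can fail. In $\Hy^{n+1}$, the current $\sum_{j\geq1}2^{jn}\cur{\{|X|=2^{-j}\}}$, with consistent orientations, is calibrated by the foliation by concentric hemispheres. Its asymptotic boundary has finite measure, but its Euclidean mass is infinite.

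(c) Theorem \ref{thm-tan} concerns almost every point and nontangential approach. We make no claim about branch points near $\xi$ when $\theta(\xi)\geq2$.
\end{remark}

Theorems \ref{thm-tan} and \ref{thm-vol} are modeled on the theorems of Fatou and of F.~and M.~Riesz, and on results of Alexander \cite{Ale}, Lawrence \cite{Law} and Dinh \cite{Dinh} on holomorphic curves with boundary of finite length. For submanifolds that are regular up to infinity, the relation between volume growth and visual volume is well known; see Gromov \cite[\S8.2]{Gro}, Bernstein \cite{Ber} and Nguyen \cite{Ngu}. There the regularity at infinity is a hypothesis, whereas here it has to be produced.

The main difficulty is that $V$ may a priori have arbitrarily large multiplicity near infinity, so that no compactness theorem applies. We first represent each point of $\Sigma$ by a probability measure at infinity, with bounds that do not involve the mass. The construction adapts the duality behind Green currents, due to Duval and Sibony \cite{DS} and used for minimal varieties in \cite{HaLa,DF}. It gives rectifiability, and it bounds the distance from $\Sigma$ to a vertical plane by an average over the boundary. At almost every point these averages are square summable over dyadic scales, by an argument in the tradition of Dorronsoro \cite{Dor} and Tolsa \cite{Tol}. Invariance under dilations shows that the mass changes between consecutive scales only by a quadratic relative error, so the multiplicity stays finite. Finally, a Green identity shows that the exceptional set carries no mass. The doubling estimate used along the way (Lemma \ref{lem-mass1}) is due to Colding and Minicozzi \cite{CM1}, and in hyperbolic space to Jiang and Xie \cite{JX2}. We include a short proof of the form we need.

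The paper is organized as follows. Section \ref{sec-pre} contains barriers and two local mass estimates. Section \ref{sec-rep} constructs the representing measures. Theorem \ref{thm-tan} is proved in Sections \ref{sec-rect} and \ref{sec-tan}, Theorem \ref{thm-vol} in Section \ref{sec-vol}, and Theorems \ref{thm-normal} and \ref{thm-Lip} in Section \ref{sec-cur}.

\section{Preliminary}\label{sec-pre}

Assumption \ref{ass} is in force throughout. Norms, derivatives and the open balls $B(\xi,r)$ are Euclidean. We regard $V$ as a measure on $\Hy^m\times G$, where $G$ is the Grassmannian of $n$-planes in $\R^m$, and its weight $\|V\|$ is \emph{hyperbolic} area. We write $P_S$ and $P_S^\perp$ for the orthogonal projections associated with $S\in G$, and $e=(0,1)$. Constants $c,C$ depend only on $m$ unless stated otherwise. We fix a smooth nondecreasing function $\gamma$ with $\gamma=0$ on $(-\infty,1]$ and $\gamma=1$ on $[2,\infty)$.

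We use the standard compactness, constancy and regularity theorems for varifolds and currents \cite{All,Fed,Sim}. We also use Anderson's monotonicity formula \cite{And}: the ratio $\|V\|(\cB_R(p))/v(R)$ is nondecreasing in $R$, and it is at least $1$ if $p\in\Sigma$.

From \cite[Theorems 6.2, 6.9 and 16.2]{Mat} we need three facts. Let $E$ be a Borel set, and let $\Theta^*$ denote upper $d$-dimensional density.
\begin{itemize}
\item[(M1)] If $\cH^d(E)<\infty$, then $\Theta^*(\cH^d\res E,\cdot)$ is positive and finite $\cH^d$-a.e.\ on $E$, and vanishes $\cH^d$-a.e.\ off $E$.
\item[(M2)] If $\nu$ is a finite measure and $\Theta^*(\nu,\cdot)\geq c>0$ on $E$, then $\cH^d(E)<\infty$.
\item[(M3)] (Marstrand, Mattila.) Let $\cH^d(E)<\infty$. Suppose that for a.e.\ $\xi\in E$ and every $\epsilon>0$ there are $r_0,\lambda>0$ with the following property. For each $r<r_0$ there is a $d$-plane $L\ni\xi$ such that $\cH^d(E\cap B(x,\epsilon r))\geq\lambda r^d$ for all $x\in L\cap B(\xi,r)$, and
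\[
\cH^d\big(E\cap B(\xi,r)\cap\{\dist(\cdot,L)>\epsilon r\}\big)<\epsilon r^d.
\]
Then $E$ is countably $d$-rectifiable.
\end{itemize}

\subsection{Barriers}
For $S\in G$, set
\[
\cL_S\psi=\tr_SD^2\psi-\frac nt\,\partial_t\psi .
\]
The hyperbolic area element is $t^{-n}$ times the Euclidean one. Hence stationarity, applied to the vector field $\phi D\psi$, reads
\begin{equation}\label{eq-stat}
\int\big(\phi\,\cL_S\psi+\langle P_SD\phi,D\psi\rangle\big)\,dV=0 .
\end{equation}
This holds whenever $\phi$ is $C^1$ near $\Sigma$, $\psi$ is $C^2$ near $\Sigma$, and the support of $\phi D\psi$ meets $\Sigma$ in a compact set. For every $S$ we have $\cL_St=-n/t$, and
\begin{equation}\label{eq-q}
\cL_Sq=0\qquad\text{for }\quad q(X)=a_0+\langle a,x\rangle+a_1|X|^2 .
\end{equation}
Every totally geodesic subspace of $\Hy^m$ is the common zero set of finitely many such functions $q$. For $\xi\in\R^{m-1}$ define
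\[
K_\xi(X)=\frac{t^{n+1}}{|X-\xi|^{2n}}\leq t^{-d},\qquad \sigma_\xi(X,S)=-\cL_SK_\xi(X).
\]

\begin{lemma}\label{lem-barrier}
(a) We have $\sigma_\xi(X,S)\geq0$. Equality holds if and only if $\xi$ lies in the ideal boundary of the totally geodesic $n$-plane tangent to $S$ at $X$.

(b) For each $\xi$ and $r>0$ there is a smooth function $\psi_{\xi,r}>0$ on $\Hy^m$ with $\cL_S\psi_{\xi,r}\leq0$ for all $S$, such that
\[
\psi_{\xi,r}\geq1\ \text{ if }|X-\xi|\leq r,\qquad \psi_{\xi,r}\leq Cr^dK_\xi\ \text{ if }|X-\xi|\geq4r.
\]
\end{lemma}

\begin{proof}
If $t\ell$ is of the form \eqref{eq-q}, the chain rule gives
\[
\cL_S\big(tf(\ell)\big)=-\frac nt\,(f-\ell f')+tf''|P_SD\ell|^2 .
\]
For (a), take $\ell=|X-\xi|^2/t$ and $f=\ell^{-n}$. Since $t^2|D\ell|^2=\ell^2$, we get
\[
\sigma_\xi=n(n+1)\,t\,\ell^{-n-2}\,|P_S^\perp D\ell|^2.
\]
As $\log\ell$ is a Busemann function at $\xi$, the vector $D\ell$ is tangent to the geodesic joining $X$ to $\xi$. This proves (a).

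For (b), take
\[
\ell=\frac{|X-\xi|^2-4r^2}{4rt},\qquad f(\ell)=\int_\ell^\infty(s-\ell)(1+s^2)^{-\frac n2-1}\,ds .
\]
Then $t^2|D\ell|^2=1+\ell^2$ and $n(f-\ell f')=(1+\ell^2)^{-n/2}=(1+\ell^2)f''$. Hence $\cL_S(tf(\ell))\leq0$. Moreover $f(\ell)\geq c|\ell|$ for $\ell\leq0$, and $f(\ell)\leq C\ell^{-n}$ for $\ell>0$. A constant multiple of $tf(\ell)/r$ therefore has the required properties.
\end{proof}

\subsection{Mass estimates near a vertical plane}
Let $L\subset\R^{m-1}$ be a $d$-dimensional linear subspace. Write $x=(y,z)\in L\times L^\perp$ and $H=L\times\R_+$. Let $D_R$ be the closed hyperbolic ball in $H$ with center $e$ and radius $R$, and let
\[
U_R=\{(y,z,t):(y,t)\in D_R,\ |z|\leq1\}.
\]
The tilt of $S$ relative to $H$ is $\mathcal E(S)=\tr(P_SP_H^\perp)=\tr(P_HP_S^\perp)$. Note that $\cL_S|z|^2=2\mathcal E(S)$.

\begin{lemma}[Mass Bound I]\label{lem-mass1}
Given $0<a<R$, there are $\epsilon,C>0$, depending only on $m,a,R$, with the following property. If $|z|\leq\beta\leq\epsilon$ on $\Sigma\cap U_{R+1}$, then
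\[
\|V\|(U_R)\leq C\|V\|(U_a),\qquad \int_{U_R\times G}\mathcal E\,dV\leq C\beta^2\|V\|(U_{R+1}).
\]
\end{lemma}

\begin{proof}
Let $\rho(y,t)=\cosh(R+1)-\cosh\dist_{\Hy}((y,t),e)$. Its only critical point on $H$ is $e$. For large $N$, the function $w_0=\exp(N\rho)-1$ therefore satisfies $\cL_Hw_0\geq1$ on $D_{R+1}\setminus D_a$. Since $w_0$ is independent of $z$, and $P_HP_S^\perp P_H$ is nonnegative with trace $\mathcal E$, we have $|\cL_Sw_0-\cL_Hw_0|\leq C_1\mathcal E(S)$ on $U_{R+1}$. Put
\[
w=w_0+C_1|z|^2-c_1,\qquad 2c_1=\min_{D_R}w_0>0 .
\]
Then $\cL_Sw\geq1$ on $U_{R+1}\setminus U_a$ for all $S$, and $w\geq c_1$ on $U_R$.

If $\epsilon<1$ and $C_1\epsilon^2<c_1$, then $w<0$ on $\Sigma\cap\partial U_{R+1}$. Hence $w_+^3$, extended by zero outside $U_{R+1}$, is admissible in \eqref{eq-stat}, and
\[
0=\int\cL_S(w_+^3)\,dV\geq3\int w_+^2\,\cL_Sw\,dV\geq3c_1^2\|V\|(U_R\setminus U_a)-C\|V\|(U_a).
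\]

For the second estimate, let $\chi(y,t)$ be a cutoff equal to $1$ on $D_R$ and supported in the interior of $D_{R+1}$. Apply \eqref{eq-stat} on $U_{R+1}$ with $\phi=\chi^2$ and $\psi=|z|^2/2$. Since $|P_Sz|\leq|z|\sqrt{\mathcal E}$, the Cauchy--Schwarz inequality gives $\int\chi^2\mathcal E\,dV\leq4\int|D\chi|^2|z|^2\,dV$.
\end{proof}

Fix a smooth function $0\leq\zeta\leq1$ that depends only on $(|x|,t)$, has compact support in $\{|x|<1,\ t>0\}$, and equals $1$ near $e$. The next estimate does not refer to any plane in its conclusion, which allows the plane to change from scale to scale.

\begin{lemma}[Mass Bound II]\label{lem-mass2}
There are a compact set $\mathcal K\subset\Hy^m$ and constants $\epsilon,C>0$, depending only on $m$ and $\zeta$, with the following property. If $\dist(x,L)\leq\beta\leq\epsilon$ on $\Sigma\cap\mathcal K$ for some $d$-dimensional linear subspace $L$, then
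\[
\int\zeta(2X)\,d\|V\|\leq(1+C\beta^2)\int\zeta(X)\,d\|V\| .
\]
\end{lemma}

\begin{proof}
Let $\chi(X)=\int_{1/2}^1\zeta(X/s)\,ds/s$, so that $\langle D\chi,X\rangle=\zeta(2X)-\zeta(X)$. By \eqref{eq-stat} with $\psi=|X|^2/2$, we have $\int\langle P_SD\chi,X\rangle\,dV=0$. Therefore
\[
\int\big(\zeta(2X)-\zeta(X)\big)\,d\|V\|=\int\langle P_S^\perp D\chi,P_S^\perp X\rangle\,dV .
\]
Choose $R$ with $\supp\chi\subset U_R$. As $\chi$ is even in $z$, the $z$-components of $D\chi$ and of $X$ are $O(|z|)$. Hence $|P_S^\perp D\chi|+|P_S^\perp X|\leq C(|z|+\sqrt{\mathcal E})$ on $U_R$.

Choose $a$ so small that $\zeta=1$ on $U_a\cap\{|z|\leq a\}$, and let $\mathcal K$ contain $U_{R+2}$ for every $L$. For small $\epsilon$, Lemma \ref{lem-mass1} bounds the last integral by
\[
C\beta^2\|V\|(U_{R+1})\leq C\beta^2\|V\|(U_a)\leq C\beta^2\int\zeta\,d\|V\|.\qedhere
\]
\end{proof}

\section{Representing Measures at Infinity}\label{sec-rep}

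The constants in this section do not depend on $V$. In particular, they are the same for all the rescalings $V_{\xi,r}$.

\begin{theorem}\label{thm-rep}
There are constants $A,C_0$, depending only on $m$, with the following property. Put
\[
\mu=\cH^d\res\Gamma_A .
\]
For each $p\in\Sigma$ there are a probability measure $\omega$ on $\R^{m-1}$ and a finite measure $W$ on $\Sigma\times G$ such that:
\begin{enumerate}
\item[(a)] for every $\phi\in C^2(\R^m)$ that is even in $t$,
\[
\int\phi\,d\omega=\phi(p)+\int\cL_S\phi\,dW;
\]
\item[(b)] $\omega(F)\leq C_0\int_FK_\xi(p)\,d\mu(\xi)$ for every Borel set $F$;
\item[(c)] $\int\sigma_\xi\,dW\leq K_\xi(p)$ for every $\xi\in\R^{m-1}$;
\item[(d)] $\int_{\{|X-\xi|\leq r\}}t^{-1}\,dW\leq C_0r^nK_\xi(p)$ for every $\xi\in\R^{m-1}$ and $r\leq t_p/4$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1. Construction.} For $0<s<t_p$, consider the compact sets $\Sigma^s=\Sigma\cap\{t\geq s\}$ and $F^s=\Sigma\cap\{t=s\}$. We claim that no function $\psi$ of class $C^2$ near $\Sigma$ satisfies both
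\[
\psi<\psi(p)\ \text{ on }F^s\qquad\text{and}\qquad \cL_S\psi>0\ \text{ on }\Sigma^s\times G .
\]
Otherwise choose $k<\psi(p)$ with $\psi<k$ on $F^s$, and let $\phi=(\psi-k)_+^2$ on $\{t>s\}$ and $\phi=0$ elsewhere. Then the left side of \eqref{eq-stat} is positive, a contradiction.

So the linear space of pairs $(\psi-\psi(p),-\cL_S\psi)$ in $C(F^s)\times C(\Sigma^s\times G)$ misses the open cone of pairs of negative functions. By the Hahn--Banach theorem there are nonnegative measures $\omega_s$ on $F^s$ and $W_s$ on $\Sigma^s\times G$, not both zero, with
\begin{equation}\label{eq-HB}
\int(\psi-\psi(p))\,d\omega_s=\int\cL_S\psi\,dW_s\qquad\text{for all such }\psi .
\end{equation}
The choice $\psi=t$ gives $n\int t^{-1}dW_s=(t_p-s)\,\omega_s(F^s)$. Thus $\omega_s\neq0$, and we normalize it to have mass one.

Along a sequence $s\to0$ we have $\omega_s\to\omega$ on $\overline\Sigma$ and $W_s\to W$ on $\overline\Sigma\times G$, weakly. Since $\int t^{-1}dW_s\leq t_p/n$, the measure $W$ does not charge $\{t=0\}$. If $\phi$ is even in $t$, then $\cL_S\phi$ is continuous up to $t=0$, and (a) follows.

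Now let $u\geq0$ be $C^2$ near $\Sigma$, with $\cL_Su\leq0$ on $\Sigma\times G$. Let $u_*(\xi)$ be the lower limit of $u(X)$ as $X\to\xi$ in $\Sigma$. By \eqref{eq-HB} and lower semicontinuity,
\begin{equation}\label{eq-super}
\int u_*\,d\omega+\int|\cL_Su|\,dW\leq u(p).
\end{equation}

\emph{Step 2. Proof of (c) and (d).} Taking $u=K_\xi$ gives (c). For (d), take $u=u_1u_2/(u_1+u_2)$ with $u_1=t/r$ and $u_2=\psi_{\xi,r}$. This is a concave increasing function of $(u_1,u_2)$, so
\[
\cL_Su\leq-\frac{u_2^2}{(u_1+u_2)^2}\,\frac n{rt}.
\]
On $\{|X-\xi|\leq r\}$ we have $u_1\leq1\leq u_2$, and so the right side is at most $-n/(4rt)$. Also $u(p)\leq u_2(p)\leq Cr^dK_\xi(p)$. Now \eqref{eq-super} gives (d).

\emph{Step 3. Proof of (b).} Taking $u=\psi_{\xi,r}$ gives $\omega(B(\xi,r))\leq Cr^dK_\xi(p)$ for $r\leq t_p/4$. By the definition of Hausdorff measure and the continuity of $K_\xi(p)$ in $\xi$, it follows that $\omega(F)\leq C\int_FK_\xi(p)\,d\cH^d$ for all Borel sets $F$.

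It remains to choose $A$ so that $\omega$ is carried by $\Gamma_A$. The set $\supp\omega\setminus\Gamma_A$ is the increasing union, as $\epsilon\to0$, of the compact sets
\[
F_\epsilon=\{\xi\in\supp\omega:\ |x-\xi|\geq At\text{ for all }(x,t)\in\Sigma\text{ with }t<\epsilon\}.
\]
Suppose $F_\epsilon\neq\emptyset$, and let $\delta(x)$ be a regularized distance to it \cite[Ch.~VI]{Ste}. Thus $\delta$ is comparable to $\dist(x,F_\epsilon)$, and $|D\delta|+\delta|D^2\delta|\leq C$ off $F_\epsilon$. Since $\cL_St^2\leq-2$, we have
\[
\cL_S(-\log\delta)\leq\frac{C_1}{\delta^2},\qquad
\cL_S\Big(\frac{t^2}{\delta^2}\Big)\leq\frac1{\delta^2}\Big(-2+C\frac t\delta+C\frac{t^2}{\delta^2}\Big).
\]
On $\Sigma\cap\{t<\epsilon\}$ we have $t/\delta\leq C/A$. So if $A=A(m)$ is large, the function $w=-\log\delta+C_1t^2/\delta^2$ satisfies $\cL_Sw\leq0$ there. For a large constant $N$,
\[
u=\big(1-\gamma(4t/\epsilon)\big)\,w+N(1+t)
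\]
is then admissible in \eqref{eq-super}, because the cutoff errors are bounded on a compact part of $\Sigma$. As $u_*=+\infty$ on $F_\epsilon$, we conclude that $\omega(F_\epsilon)=0$.
\end{proof}

We write $\omega_p$ for any such measure $\omega$. By (a) and \eqref{eq-q}, for every $X=(x,t)\in\Sigma$,
\begin{equation}\label{eq-mom}
\int\eta\,d\omega_X(\eta)=x,\qquad\int|\eta-x|^2\,d\omega_X(\eta)=t^2 .
\end{equation}
In particular, by Chebyshev's inequality,
\begin{equation}\label{eq-cheb}
\omega_X(B(x,2t))\geq3/4 .
\end{equation}

\begin{corollary}\label{cor-rep}
Let $X=(x,t)\in\Sigma$. For every function $q$ as in \eqref{eq-q} and every affine subspace $L\subset\R^{m-1}$,
\begin{align}
\mu(B(x,2t))&\geq c\,t^d,\label{eq-lower}\\
|q(X)|&\leq C_0\int|q(\eta)|\,K_\eta(X)\,d\mu(\eta),\label{eq-qbound}\\
\dist(x,L)&\leq C_0\int\dist(\eta,L)\,K_\eta(X)\,d\mu(\eta).\label{eq-height}
\end{align}
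\end{corollary}

\begin{proof}
Combine (b) with, respectively, \eqref{eq-cheb} and $K_\eta\leq t^{-d}$; the identity $q(X)=\int q\,d\omega_X$; and Jensen's inequality with \eqref{eq-mom}.
\end{proof}

\section{From Finite Measure to Rectifiability}\label{sec-rect}

In this section and the next we assume that $\mu$ is finite. Let $\Sigma_{\xi,r}$ be the support of $V_{\xi,r}$, and let $\mu_{\xi,r}(F)=r^{-d}\mu(\xi+rF)$. This is the measure associated with $V_{\xi,r}$ in Theorem \ref{thm-rep}.

\begin{lemma}\label{lem-blow}
Suppose that $\Theta^*(\mu,\xi)<\infty$, that $r_j\to0$, and that $\mu_{\xi,r_j}\to\nu$ weakly. Let $\Sigma_\infty\subset\Hy^m$ be the closed set of subsequential limits of points $X_j\in\Sigma_{\xi,r_j}$.
\begin{enumerate}
\item[(a)] If $(x,t)\in\Sigma_\infty$, then $\nu(\overline B(x,2t))\geq ct^d$.
\item[(b)] If $\nu$ is supported in the ideal boundary of a totally geodesic $n$-plane $\Pi$, then $\Sigma_\infty\subset\Pi$.
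\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq-lower}. For (b), apply \eqref{eq-qbound} to $V_{\xi,r_j}$ and to the functions $q$ defining $\Pi$. We have $\mu_{\xi,r_j}(B(0,R))\leq C(\xi)R^d$ for all $R$, and the integrands are $O(|\eta|^{-2d})$ at infinity. So we may pass to the limit, and we obtain $q=0$ on $\Sigma_\infty$.
\end{proof}

\begin{theorem}\label{thm-rect}
If $\mu$ is finite, then $\Gamma_c$ is countably $d$-rectifiable and $\cH^d(\Gamma_c\setminus\Gamma_A)=0$.
\end{theorem}

\begin{proof}
Fix $p\in\Sigma$ and measures $\omega,W$ as in Theorem \ref{thm-rep}. Write $\omega=h\mu$, and let $E=\{\xi\in\Gamma_A:h(\xi)>0\}$. We first show that $E$ is rectifiable.

\emph{Step 1. Good points.} Define a measure $\tau$ on $\Hy^m$ by
\[
\tau(F)=\int_{F\times G}\int\sigma_\eta(X,S)\,d\mu(\eta)\,dW(X,S).
\]
It is finite by Theorem \ref{thm-rep}(c). As a measure on $\R^m$ it is singular with respect to $\mu$. By (M1) and the differentiation theorem for Radon measures, almost every $\xi\in E$ satisfies $0<\Theta^*(\mu,\xi)<\infty$ and
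\begin{equation}\label{eq-good}
\int_{B(\xi,r)}|h-h(\xi)|\,d\mu+\mu(B(\xi,r)\setminus E)+\tau(B(\xi,r))=o(r^d).
\end{equation}
Fix such a point $\xi$.

\emph{Step 2. Nonzero blow-ups are flat.} Suppose that $r_j\to0$ and $\mu_j:=\mu_{\xi,r_j}\to\nu\neq0$. We claim that there is a $d$-dimensional linear subspace $L$ with
\begin{equation}\label{eq-flat}
\supp\nu=L,\qquad \nu(B(x,s))\geq cs^d\quad\text{for all }x\in L,\ s>0 .
\end{equation}

Let $W_j$ be $r_j^{-d-2}$ times the image of $W$ under $X\mapsto(X-\xi)/r_j$. By Theorem \ref{thm-rep}(d), the integrals $\int_{\{|X|\leq R\}}t^{-1}dW_j$ are bounded for each $R$. After passing to a subsequence, $W_j\to W_\infty$ on $\{t\geq0\}\times G$, and $W_\infty$ is carried by $\Sigma_\infty\times G$. Rescaling Theorem \ref{thm-rep}(a) and using \eqref{eq-good}, we get
\begin{equation}\label{eq-lim}
h(\xi)\int\phi\,d\nu=\int\cL_S\phi\,dW_\infty\qquad\text{for all }\phi\in C_c^2(\R^m)\text{ even in }t.
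\end{equation}
In particular $W_\infty\neq0$. Choose $(X_0,S_0)\in\supp W_\infty$ with $X_0\in\Hy^m$, and let $\Pi$ be the totally geodesic $n$-plane tangent to $S_0$ at $X_0$.

The function $\sigma$ is homogeneous of degree $-d-2$ in $(\eta,X)$. Hence, for each $R$,
\begin{align*}
\int_{\{|X|<R\}}\int\sigma_\eta\,d\mu_j(\eta)\,dW_j&=r_j^{-d}\,\tau(B(\xi,Rr_j))\longrightarrow0,\\
\int_{\{|X|<R\}}\sigma_0\,dW_j&=\int_{\{|X-\xi|<Rr_j\}}\sigma_\xi\,dW\longrightarrow0,
\end{align*}
by \eqref{eq-good} and Theorem \ref{thm-rep}(c). By continuity, $\sigma_\eta(X_0,S_0)=0$ for every $\eta\in\{0\}\cup\supp\nu$. By Lemma \ref{lem-barrier}(a), all these points lie in the ideal boundary of $\Pi$. Lemma \ref{lem-blow}(b) then gives $\Sigma_\infty\subset\Pi$.

If $\Pi$ were a hemisphere, we could take $\phi=1$ near $\overline\Pi$ in \eqref{eq-lim} and obtain $\nu=0$. Thus $\Pi=L\times\R_+$, with $0\in L$.

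Next we show that $\Sigma_\infty=\Pi$. Given a point of $\Pi$, move it to $e$ by a similarity preserving $\Pi$. Choose $R$ so that $X_0$ is interior to $U_R$. For large $j$, the rescaled varifolds have positive mass in $U_R$, and their height $|z|$ in $U_{R+1}$ tends to zero. By Lemma \ref{lem-mass1}, for each $a>0$ their supports eventually meet $U_a$. Hence the given point belongs to $\Sigma_\infty$. Now \eqref{eq-flat} follows from Lemma \ref{lem-blow}(a).

\emph{Step 3. Rectifiability of $E$.} Let $\varphi$ be continuous, with $1_{B(0,1)}\leq\varphi\leq1_{B(0,2)}$. The function $r\mapsto\int\varphi\,d\mu_{\xi,r}$ is continuous, so its limit values as $r\to0$ form an interval. By Step 2, each limit value is either $0$ or at least $c$. Some limit value is positive, since $\Theta^*(\mu,\xi)>0$. Hence no blow-up vanishes, and all of them satisfy \eqref{eq-flat}.

By \eqref{eq-good}, the measure $\cH^d\res E$ has the same blow-ups at $\xi$. By compactness, the hypothesis of (M3) holds at $\xi$, with $\lambda$ a small multiple of $\epsilon^d$. Thus $E$ is rectifiable.

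\emph{Step 4. Conclusion.} Let $\Gamma'$ be the rectifiable part of $\Gamma_A$. We have shown that every measure $\omega_p$ is carried by $\Gamma'$. So \eqref{eq-lower} holds with $\cH^d\res\Gamma'$ in place of $\mu$. It follows that $\Theta^*(\cH^d\res\Gamma',\xi)>0$ at every $\xi\in\Gamma_c$. By (M1), $\cH^d(\Gamma_c\setminus\Gamma')=0$.
\end{proof}

\section{From Rectifiability to Tangent Half-Planes}\label{sec-tan}

Put $r_j=2^{-j}$ and $k_r(s)=r^n(r+s)^{-2n}$. We will use the bound
\begin{equation}\label{eq-ksum}
\sum_jk_{r_j}(s)\leq Cs^{-n}.
\end{equation}
The next lemma is a variant of the square function estimate in \cite{Tol}, with tails and with planes through the base point.

\begin{lemma}\label{lem-beta}
For $\mu$-almost every $\xi$ there are affine $d$-planes $L_j\ni\xi$ such that
\[
\beta_j=\int\dist(\eta,L_j)\,k_{r_j}(|\eta-\xi|)\,d\mu(\eta)\qquad\text{satisfies}\qquad\sum_{j\geq1}\beta_j^2<\infty .
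\]
\end{lemma}

\begin{proof}
By Theorem \ref{thm-rect}, it suffices to treat $\xi=(y_0,f(y_0))$ for almost every $y_0\in\R^d$, where $f:\R^d\to\R^{m-n}$ is Lipschitz with compact support. Constants may depend on $f$. Let $f_r$ be the mollification defined by $\widehat{f_r}(\varsigma)=\exp(-r^2|\varsigma|^2)\widehat f(\varsigma)$. Let $L_j$ be the graph of
\[
a_j(y)=f(y_0)+Df_{r_j}(y_0)(y-y_0).
\]
For $\eta=(y,z)$ we have $\dist(\eta,L_j)\leq|z-f(y)|+|f(y)-a_j(y)|$. We estimate the two contributions separately.

\emph{The part off the graph.} We have $|\eta-\xi|\geq c(|y-y_0|+|z-f(y)|)$. By \eqref{eq-ksum} and $n=d+1$,
\begin{multline*}
\int_{\R^d}\sum_j\int|z-f(y)|\,k_{r_j}(|\eta-\xi|)\,d\mu\,dy_0\\
\leq C\int\!\!\int_{\R^d}\frac{|z-f(y)|\,dy_0}{(|y-y_0|+|z-f(y)|)^n}\,d\mu\leq C\mu(\R^{m-1}).
\end{multline*}
So this contribution is summable in $j$ for almost every $y_0$.

\emph{Reduction to Lebesgue measure.} Let $\pi$ be the projection of $\mu$ to $\R^d$. The second contribution is at most $\int|f-a_j|\,k_{r_j}(|y-y_0|)\,d\pi(y)$. Consider the closed set
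\[
F=\{y:\pi(B(y,s))\leq Ms^d\text{ for all }s>0\}.
\]
By the maximal theorem, its complement has measure tending to $0$ as $M\to\infty$. So we may fix $M$ and assume $y_0\in F$.

On $F$ we have $\pi\leq CM\,dy$, and each Whitney cube $I$ of $\R^d\setminus F$ satisfies $\pi(I)\leq CM|I|$. For $y,y'\in I$, the distances $|y-y_0|$ and $|y'-y_0|$ are comparable, and
\[
|f-a_j|(y)\leq|f-a_j|(y')+C\dist(y,F).
\]
Averaging in $y'$, we bound the second contribution by
\[
CM\int|f-a_j|\,k_{r_j}(|y-y_0|)\,dy+C\int\dist(y,F)\,k_{r_j}(|y-y_0|)\,d\pi(y).
\]
The last term is summable in $j$ for almost every $y_0\in F$. This follows from \eqref{eq-ksum} and the bound $\int_F\dist(y,F)|y-y_0|^{-n}dy_0\leq C$.

\emph{The main term.} Let $b_j(y_0)=\int|f-a_j|\,k_{r_j}(|y-y_0|)\,dy$. Substitute $y=y_0+r_ju$, and use the Cauchy--Schwarz inequality and Plancherel's theorem. This gives
\[
\int b_j^2\,dy_0\leq Cr_j^{-2}\int\!\!\int|\widehat f(\varsigma)|^2\,\frac{|\mathfrak p(u,r_j\varsigma)|^2}{(1+|u|)^{2n}}\,du\,d\varsigma,
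\]
where $\mathfrak p(u,\varsigma)=\exp(i\langle u,\varsigma\rangle)-1-i\exp(-|\varsigma|^2)\langle u,\varsigma\rangle$. We have
\[
|\mathfrak p(u,\varsigma)|\leq C(1+|u|)^{5/4}\min\{|\varsigma|^{5/4},1\}.
\]
The integral in $u$ converges, since $2n-\frac52>d$. Also $\sum_jr_j^{-2}\min\{(r_j|\varsigma|)^{5/2},1\}\leq C|\varsigma|^2$. Therefore $\int\sum_jb_j^2\,dy_0\leq C\|Df\|_{L^2}^2<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-tan}]
By Theorem \ref{thm-rect}, $\Gamma_c$ is rectifiable and $\mu=\cH^d\res\Gamma_c$. Fix $\xi\in\Gamma_c$ at which Lemma \ref{lem-beta} holds and $\mu_{\xi,r}\to\cH^d\res L$, where $L=T_\xi\Gamma_c$. Almost every $\xi$ has these properties. By Lemma \ref{lem-blow}(b), all limit points in $\Hy^m$ of the sets $\Sigma_{\xi,r}$, as $r\to0$, lie in $H_\xi$.

Let $I(r)=\int\zeta\,d\|V_{\xi,r}\|$. For $X$ in the compact set $\mathcal K$ of Lemma \ref{lem-mass2}, we have $K_\eta(X)\leq C(1+|\eta|)^{-2n}$. Hence \eqref{eq-height}, applied to $V_{\xi,r_j}$, gives
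\[
\dist(x,L_j-\xi)\leq C\beta_j\qquad\text{on }\Sigma_{\xi,r_j}\cap\mathcal K .
\]
By Lemma \ref{lem-mass2}, $I(r_{j+1})\leq(1+C\beta_j^2)\,I(r_j)$ for all large $j$. Since $\sum\beta_j^2<\infty$, the sequence $I(r_j)$ is bounded.

Lemma \ref{lem-mass1}, applied with the plane $H_\xi$, now shows that the masses of $V_{\xi,r_j}$ are bounded on every compact subset of $\Hy^m$. Each $V_{\xi,r}$ with $r\leq1$ is a bounded dilation of some $V_{\xi,r_j}$. So
\begin{equation}\label{eq-bdd}
\sup_{0<r\leq1}\|V_{\xi,r}\|(\mathcal K')<\infty\qquad\text{for every compact }\mathcal K'\subset\Hy^m .
\end{equation}

By Allard's compactness theorem and the constancy theorem, every sequence $r\to0$ has a subsequence along which $V_{\xi,r}\to k|H_\xi|$, for some integer $k\geq0$. The limit values of the continuous function $I(r)$ form an interval and lie in a discrete set. Hence $k=\theta(\xi)$ does not depend on the sequence.

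Since $\xi\in\Gamma_c$, the sets $\Sigma_{\xi,r}$ meet a fixed compact set along some sequence $r\to0$. The monotonicity formula then gives $\theta(\xi)\geq1$. If $\theta(\xi)=1$, Allard's regularity theorem shows that the convergence is smooth on compact sets, which is the last assertion.
\end{proof}

The function $\theta$ is measurable, being a constant multiple of the pointwise limit of the functions $\xi\mapsto I(r)$.

\section{Volume Growth Theorem}\label{sec-vol}

Put $\kappa(\tau)=\tau\gamma'(\tau)$, so that $\int\kappa\,d\tau/\tau=1$. Let $w_s(t)=\int_0^t\varrho^n\gamma(\varrho/s)\,d\varrho$. This function vanishes for $t\leq s$, and
\[
\cL_Sw_s=t^d\big(\kappa(t/s)|P_Se|^2-n\gamma(t/s)|P_S^\perp e|^2\big).
\]
Applying \eqref{eq-stat} twice, we obtain for every $\psi\in C^2(\Hy^m)$ the Green identity
\begin{equation}\label{eq-green}
\int\psi\,t^d\kappa(t/s)|P_Se|^2\,dV=n\int\psi\,t^d\gamma(t/s)|P_S^\perp e|^2\,dV+\int w_s\,\cL_S\psi\,dV .
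\end{equation}

\begin{lemma}\label{lem-finite}
If $\|V\|(\cB_R(p))=O(e^{dR})$, then $\cH^d(\Gamma_c)<\infty$.
\end{lemma}

\begin{proof}
Since $\Sigma$ is bounded, the hypothesis gives $\|V\|(\{t\geq s\})\leq C(V)s^{-d}$. So the measures $t^d\kappa(t/s)\|V\|$ converge, along a sequence $s\to0$, to a finite measure $\nu$ on $\R^{m-1}$.

Let $X_0=(x_0,t_0)\in\Sigma$, and put $\phi=4-t_0^{-2}|X-x_0|^2$ and $\psi=\phi_+^3$. By \eqref{eq-q},
\[
\cL_S\psi=24\,\phi_+\,t_0^{-4}|P_S(X-x_0)|^2\geq0.
\]
On $B(X_0,t_0/10)$ we have $|P_S^\perp e|^2+t_0^{-2}|P_S(X-x_0)|^2\geq c$ for all $S$. Letting $s\to0$ in \eqref{eq-green}, and using the monotonicity formula, we get
\[
\nu(\overline B(x_0,2t_0))\geq c\,t_0^d\,\|V\|(B(X_0,t_0/10))\geq c\,t_0^d .
\]
Hence $\Theta^*(\nu,\cdot)\geq c$ on $\Gamma_A$, and $\mu$ is finite by (M2). Theorem \ref{thm-rect} completes the proof.
\end{proof}

For the rest of this section we assume $\cH^d(\Gamma_c)<\infty$. Call a continuous function $\Phi(x,\tau,S)\geq0$ on $\R^{m-1}\times\R_+\times G$ \emph{admissible} if, for some $b>1$, it vanishes unless $1/b\leq\tau\leq b$. Put
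\[
\Lambda_s(\Phi)=\int\Phi(x,t/s,S)\,t^d\,dV,\qquad
\Lambda(\Phi)=\int\theta(\xi)\int_0^\infty\Phi(\xi,\tau,H_\xi)\,\frac{d\tau}\tau\,d\mu(\xi).
\]
For a compact set $E\subset\R^{m-1}$, let $\Omega_E=\{(x,t):\dist(x,E)\leq2t\}$.

\begin{lemma}\label{lem-fatou}
(a) For every admissible $\Phi$ we have $\liminf_{s\to0}\Lambda_s(\Phi)\geq\Lambda(\Phi)$.

(b) For every $\epsilon>0$ there is a compact set $E$ with $\mu(\R^{m-1}\setminus E)<\epsilon$ and
\[
\limsup_{s\to0}\int_{\Omega_E}t^d\kappa(t/s)\,d\|V\|\leq\int\theta\,d\mu .
\]
\end{lemma}

\begin{proof}
Let $\varphi\geq0$ be a continuous radial function on $\R^{m-1}$, equal to $1$ on $B(0,2b)$ and supported in $B(0,2b+1)$. Put
\[
M_s(x)=s^{-d}\int\varphi\Big(\frac{x-\eta}s\Big)\,d\mu(\eta).
\]
By \eqref{eq-lower}, $M_s(x)\geq cb^{-d}$ whenever $(x,t)\in\Sigma$ and $s/b\leq t\leq bs$. By Fubini's theorem, $\Lambda_s(\Phi)=\int F_s\,d\mu$, where
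\[
F_s(\xi)=\int\Phi(\xi+sx,\tau,S)\,\frac{\varphi(x)}{M_s(\xi+sx)}\,\tau^d\,dV_{\xi,s}(x,\tau,S).
\]
Let $\xi$ be as in the proof of Theorem \ref{thm-tan}. Then $M_s(\xi+sx)$ converges, locally uniformly in $x$, to a continuous function that equals $\int_L\varphi\,d\cH^d$ on $L$. The area element of $H_\xi$ is $\tau^{-n}\,dx\,d\tau$. Therefore
\[
F_s(\xi)\longrightarrow\theta(\xi)\int_0^\infty\Phi(\xi,\tau,H_\xi)\,\frac{d\tau}\tau ,
\]
and (a) follows from Fatou's lemma.

For (b), take $\Phi=\kappa(\tau)$ and $b=2$. Let $O=\{|x|<20,\ \frac12<t<3\}$. By \eqref{eq-bdd}, we can choose a compact set $E$ with $\mu(\R^{m-1}\setminus E)<\epsilon$ on which $\sup_{s\leq1}\|V_{\xi,s}\|(O)$ is bounded.

Let $F_s^E\leq F_s$ be defined as above, with $V$ restricted to $\Omega_E$. The integral in (b) equals $\int F^E_s\,d\mu$. If $F_s^E(\xi)\neq0$, there is $\xi'\in E$ with $|\xi-\xi'|\leq9s$, and then $F_s^E(\xi)\leq C\|V_{\xi',s}\|(O)$. So the functions $F_s^E$ are uniformly bounded. Since $\limsup F_s^E\leq\theta$ almost everywhere, (b) follows.
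\end{proof}

The key point is that the complement of $\Omega_E$ contributes nothing in the limit. We show this without estimating the mass there, by cutting it off with a subsolution.

\begin{theorem}\label{thm-flux}
We have
\begin{equation}\label{eq-flux}
n\int t^d\,|P_S^\perp e|^2\,dV=\int\theta\,d\mu\in[0,\infty].
\end{equation}
If this quantity is finite, then $\Lambda_s(\Phi)\to\Lambda(\Phi)$ for every admissible $\Phi$.
\end{theorem}

\begin{proof}
Let $J$ be the left side of \eqref{eq-flux}. By \eqref{eq-green} with $\psi=1$ and monotone convergence,
\begin{equation}\label{eq-J}
\Lambda_s\big(\kappa(\tau)|P_Se|^2\big)\longrightarrow J .
\end{equation}
The planes $H_\xi$ are vertical, so Lemma \ref{lem-fatou}(a) gives $J\geq\int\theta\,d\mu$.

For the reverse inequality, take $E$ from Lemma \ref{lem-fatou}(b), and put
\[
u(X)=2C_0\int_{\R^{m-1}\setminus E}K_\eta(X)\,d\mu(\eta),\qquad\psi=(1-u)_+^3 .
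\]
By Lemma \ref{lem-barrier}(a), $\cL_Su\leq0$, and so $\cL_S\psi\geq0$. If $X\in\Sigma\setminus\Omega_E$, then $B(x,2t)$ misses $E$. By \eqref{eq-cheb} and Theorem \ref{thm-rep}(b), $u(X)\geq3/2$. Thus $0\leq\psi\leq1_{\Omega_E}$ on $\Sigma$. Now \eqref{eq-green} and Lemma \ref{lem-fatou}(b) give
\[
n\int\psi\,t^d|P_S^\perp e|^2\,dV\leq\int\theta\,d\mu .
\]
Since $u\leq2C_0\epsilon t^{-d}$, we have $\psi\to1$ pointwise as $\epsilon\to0$. Fatou's lemma gives $J\leq\int\theta\,d\mu$.

Suppose now that $J<\infty$. Then $\Lambda_s(\kappa|P_S^\perp e|^2)\to0$ by dominated convergence. Together with \eqref{eq-J}, this gives $\Lambda_s(\kappa)\to\Lambda(\kappa)$. The same then holds for every finite sum $\Phi_1=\sum c_i\kappa(\tau/\tau_i)$ with $c_i,\tau_i>0$. We may cut off any admissible $\Phi$ outside a bounded set of $x$, and it is then dominated by such a sum. Applying Lemma \ref{lem-fatou}(a) to both $\Phi$ and $\Phi_1-\Phi$ proves the convergence.
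\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-vol}]
The limit exists by monotonicity. If $\cH^d(\Gamma_c)=\infty$, it is infinite by Lemma \ref{lem-finite}. Suppose then that $\cH^d(\Gamma_c)<\infty$.

Put $s=e^{-R}$ and $t=s\tau$. The ball $\cB_R(p)$ is given by
\[
|x-x_p|^2+t_p^2+s^2\tau^2<\tau t_p(1+s^2).
\]
As $s\to0$, this region converges to $\{\tau>2/\lambda_p(x)\}$. Moreover
\[
s^d\|V\|(\cB_R(p))=\int_{\cB_R(p)}\tau^{-d}\,t^d\,d\|V\| .
\]
If $\int\theta\,d\mu=\infty$, this tends to infinity by Lemma \ref{lem-fatou}(a).

Otherwise Theorem \ref{thm-flux} shows that $\|V\|(\{s\leq t\leq2s\})\leq C(V)s^{-d}$ for all $s$. So the part $\{\tau>b\}$ of the last integral is $O(b^{-d})$, uniformly in $s$. Applying Theorem \ref{thm-flux} on the remaining part, we get
\[
s^d\|V\|(\cB_R(p))\longrightarrow\int\theta(\xi)\int_{2/\lambda_p(\xi)}^\infty\frac{d\tau}{\tau^{d+1}}\,d\mu(\xi)=\frac1{2^dd}\int\theta\lambda_p^d\,d\mu .
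\]
Since $s^dv(R)\to|\mathbb S^d|/(2^dd)$, this proves \eqref{eq-vol}.
\end{proof}

\section{Mass Bounds for Area-Minimizing Currents}\label{sec-cur}

Let $T$ and $\Gamma$ be as in Theorem \ref{thm-normal}. The varifold $V$ associated with $T$ satisfies Assumption \ref{ass}, and $\Gamma_c\subset\Gamma$. Extend $\theta$ by zero to $\Gamma\setminus\Gamma_c$.

Orient the approximate tangent planes $L$ of the rectifiable part of $\Gamma$ measurably, and orient $H=L\times\R_+$ so that $\partial\cur H=\cur L$. An integral cycle $B$ supported in $\Gamma$ is then determined by an integer multiplicity $b\in L^1(\cH^d\res\Gamma)$, which vanishes on the purely unrectifiable part. Rescaled currents and sets carry the subscript $\xi,r$ as before.

\begin{lemma}\label{lem-degree}
If $T$ spans $B$, then $\theta=|b|$ almost everywhere on $\Gamma$. Moreover $T_{\xi,r}\to b(\xi)\cur H$ in $\Hy^m$ at almost every point $\xi$ of the rectifiable part of $\Gamma$.
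\end{lemma}

\begin{proof}
On the purely unrectifiable part, $\theta=b=0$ almost everywhere. At almost every other point $\xi\in\Gamma$ we have the following three properties.
\begin{itemize}
\item $\cH^d\res\Gamma_{\xi,r}\to\cH^d\res L$.
\item $V_{\xi,r}\to\theta(\xi)|H|$, and $\Sigma_{\xi,r}$ accumulates in $\Hy^m$ only on $H$. For $\xi\notin\Gamma_c$ this holds because $\Sigma_{\xi,r}$ leaves every compact set.
\item There is a $C^1$ graph $\mathcal G$, tangent to $\xi+L$ at $\xi$, such that $B-b(\xi)\cur{\mathcal G}$ has mass $o(r^d)$ in $B(\xi,r)$.
\end{itemize}
Use the coordinates $(y,z,t)$ of Section \ref{sec-pre}. Choose $R$ so that the interior of $D_R$ contains $\{|y|\leq1,\ 1\leq t\leq2\}$. For small $r$, the constancy theorem shows that the projection of $T_{\xi,r}\res U_R$ to $H$ equals $k_r\cur H$ in the interior of $D_R$, for some integer $k_r$. We claim that $k_r=b(\xi)$ for small $r$.

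Consider the compact set
\[
Y_r=\big\{y:\ |y|\leq1,\ (y,z,t)\in\Sigma_{\xi,r}\cup\Gamma_{\xi,r}\text{ for some }\tfrac12\leq|z|\leq1,\ 0\leq t\leq2\big\}.
\]
We first show that $\cH^d(Y_r)\to0$. Let $N=\{|x|\leq3,\ |z|\geq\frac14\}$, so that $\cH^d(\Gamma_{\xi,r}\cap N)\to0$. The points with $t=0$ in the definition of $Y_r$ lie in $\Gamma_{\xi,r}\cap N$. For small $r$, all the others have $t<1/10$, so that $B(x,2t)\subset N$. By \eqref{eq-lower} and the $5r$-covering lemma, their projections are covered by balls with radii $\rho_i$ satisfying
\[
\sum_i\rho_i^d\leq C\cH^d(\Gamma_{\xi,r}\cap N).
\]
This proves that $\cH^d(Y_r)\to0$.

So for small $r$ we can choose a smooth function $0\leq\varphi\leq1$, compactly supported in $\{|y|<1\}\setminus Y_r$, with $\int\varphi\,dy\geq c$. Let $\chi(z)$ be a cutoff equal to $1$ for $|z|\leq\frac12$ and supported in $\{|z|<1\}$. Put
\[
\alpha=\varphi(y)\chi(z)\,dy^1\wedge\dots\wedge dy^d .
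\]
Then $d\alpha$ vanishes near $\Gamma_{\xi,r}$ and on $\Sigma_{\xi,r}\cap\{t\leq2\}$.

Let $Z_s$ be the projected slices of $T_{\xi,r}$. The number $Z_s(\alpha)=(T_{\xi,r}\res\{t>s\})(d\alpha)$ is independent of $s\in(0,2)$. For small $s$ it equals $B_{\xi,r}(\alpha)$, because $T$ spans $B$. Averaging over $s\in(1,2)$ against $\gamma'(s)$, we obtain
\[
B_{\xi,r}(\alpha)=T_{\xi,r}(\gamma(t)\,d\alpha)=-T_{\xi,r}(d\gamma\wedge\alpha)=k_r\int\varphi\,dy .
\]
On the other hand, $B_{\xi,r}(\alpha)=b(\xi)\int\varphi\,dy+o(1)$, uniformly in $\varphi$. Since $k_r$ and $b(\xi)$ are integers, the claim follows.

By \eqref{eq-bdd} and the compactness theorem for minimizing currents \cite[Theorem 34.5]{Sim}, every sequence $T_{\xi,r}$ with $r\to0$ has a subsequence that converges together with its mass measures. The limit is a cycle supported in $H$, so it equals $b(\xi)\cur H$ by the claim. Convergence of the masses gives $\theta(\xi)=|b(\xi)|$.
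\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-normal}]
(1)$\Rightarrow$(2). By Lemma \ref{lem-degree}, $\theta\mu=\|B\|$ is a finite measure. Theorem \ref{thm-vol} then gives (2).

(2)$\Rightarrow$(3). We have $\|T\|(\{t\geq s\})\leq C(T)s^{-d}$. Hence the Euclidean mass $\int t^n\,d\|T\|$ is finite. For a smooth $d$-form $\alpha$ on $\R^m$,
\[
T(d\alpha)=\lim_{s\to0}T\big(\gamma(t/s)\,d\alpha\big)=-\lim_{s\to0}T\big(d(\gamma(t/s))\wedge\alpha\big).
\]
The last expression is at most $Cs^{n-1}\|T\|(\{t\geq s\})\sup|\alpha|\leq C(T)\sup|\alpha|$ in absolute value. So $\partial T$ has finite mass.

(3)$\Rightarrow$(1). By the boundary rectifiability theorem, $T$ is an integral current. Its boundary is supported in $\Gamma$. The vertical projection of $T\res\{t\leq s\}$ is a homology between $Z_s$ and $\partial T$, and for small $s$ it lies in any given neighborhood of $\Gamma$. So $T$ spans $\partial T$.

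Under these conditions, Lemma \ref{lem-degree} applies both to $B$ and to $\partial T$. It expresses the multiplicity of each in terms of the blow-ups of $T$. Thus $\partial T=B$ and $\theta\mu=\|\partial T\|$. Inequality \eqref{eq-sharp}, with equality in the limit, follows from Theorem \ref{thm-vol} and the monotonicity formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Lip}]
The set $\Gamma$ has finite measure. It is a compact topological manifold, so there is a retraction $\rho:U_0\to\Gamma$ from an open neighborhood $U_0\subset\R^{m-1}$. For almost all small $s$, the cycles $Z_s$ are homologous to one another in $U_0$. Hence the class $\rho_*[Z_s]\in H_d(\Gamma;\mathbb Z)$ does not depend on $s$. It is represented by an integral cycle $B=\sum_iQ_i\cur{\Gamma_i}$.

Given a neighborhood $U$ of $\Gamma$, choose a smaller one $U'\subset U_0$ such that the segment from $x$ to $\rho(x)$ lies in $U$ for every $x\in U'$. For small $s$, the cycle $Z_s$ is supported in $U'$, and so it is homologous to $B$ in $U$. Thus $T$ spans $B$, and Theorem \ref{thm-normal} applies.
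\end{proof}

\end{document}
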